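\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Mad}{\mathrm{Mad}}
\newcommand{\den}{\mathrm{den}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{defi}{Definition}[section]

\begin{document}
\title{Potential well in the mixed Littlewood problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The mixed Littlewood problem asks how small $q|q|_\D\|qx\|$ must become, where $|\cdot|_\D$ is the pseudo-absolute value attached to a sequence of integers $\D$. We treat it as a hitting time problem and find, for every $\D$, the critical weight $f_\D$. There are two results, both with an absolute constant $C$.
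(1) The set of $x$ with $\liminf qf_\D(q)|q|_\D\|qx\|\ge c$ has Hausdorff dimension at least $1-Cc$. Since $f_\D(q)=O(\log q)$, this proves the mixed full-dimension conjecture of Badziahin and Velani.
(2) For $c\le1$ the same set has packing dimension at most $1-c/C$. Hence no weight of smaller order gives full dimension.
\end{abstract}

\tableofcontents

\section{Introduction}

Diophantine approximation and the theory of hitting times are linked by a simple dictionary. A number is badly approximable when it keeps a prescribed distance from every fraction. Sort the fractions by height, let the $k$-th target be the union of the forbidden intervals at the $k$-th scale, and let $T(x)$ be the index of the first target containing $x$. Then
\[
x\text{ keeps all the prescribed distances}\qquad\text{if and only if}\qquad T(x)=\infty .
\]
The measure of $\{T>k\}$ is a product of conditional probabilities. The task is to show that each factor has the size suggested by the measure of the target.

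Abadi, Amorim and Gallo \cite{AAG} do this for patterns in mixing processes. They show that the conditional probability of a hit is close to the measure of the target times its \emph{potential well}, an escape probability which corrects for clusters of hits. A second moment argument then keeps the well away from zero. An analogous escape probability and second moment bound appear in our treatment of the following problem.

\vspace{0.2cm}

Let $\|\cdot\|$ be the distance to the nearest integer and let $|\cdot|_\D$ be a pseudo-absolute value, for instance a $p$-adic one. Put
\[
\Mad^\lambda_\D=\Big\{x:\ \liminf_{q\to\infty}q(\log q)^\lambda|q|_\D\|qx\|>0\Big\}.
\]
The mixed Littlewood conjecture of de Mathan and Teuli\'e \cite{MT} says that $\Mad^0_\D$ is empty. Badziahin and Velani \cite{BV} asked which set plays the role of the badly approximable numbers in this setting. For bounded $\D$ they proposed $\Mad^1_\D$ and conjectured that it has full dimension (their statement [ML2]). They proved this with an additional factor $\log\log q$. They left open whether $\Mad^1_\D$ is nonempty ([ML4]), and whether $\dim\Mad^\lambda_\D<1$ for $0<\lambda<1$.

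Theorem \ref{th:lower} proves the conjecture, and Theorem \ref{th:upper} answers the last question. Neither needs $\D$ to be bounded. Together they identify the critical weight for \emph{every} $\D$ and give the exact order of the codimension at that weight.

\vspace{0.2cm}

The iterated logarithm has the following origin. At a given scale the target is a union of about $m=\log q$ families of intervals, each family of measure about $c/m$. One family looks evenly spread only on intervals much longer than its own, which belong to the construction about $\log m$ steps earlier. During those steps the surviving set may shrink by a factor $m^{-Cc}$. This forces $c$ to be of order $1/\log m$.

We use the fact that the union is better spread than its members. On short windows it resembles a Poisson process whose intensity is scaled by a potential well. On long windows it decorrelates because of the spectral gap for congruence subgroups. We then average the target on windows of increasing length, passing only the excess over the mean to the next window.

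\vspace{0.2cm}

Section \ref{sec:setting} fixes the setting and reviews earlier work. Section \ref{sec:results} states the theorems, and Section \ref{sec:proofs} proves them.

\section{Hitting times for the mixed Littlewood problem}\label{sec:setting}

\subsection{The framework of pseudo-absolute values}

Let $\D=(d_n)_{n\ge1}$ be any sequence of integers $d_n\ge2$. Put $D_0=1$ and $D_n=d_1\cdots d_n$. For a positive integer $q$ let
\[
|q|_\D=\min\{1/D_n:\ D_n\mid q\},\qquad H(q)=q^2|q|_\D .
\]
As in \cite{BV}, $H(q)$ is called the height. It satisfies $q\le H(q)\le q^2$.

We work on $\T=\R/\Z$. Lebesgue measure is written $|\cdot|$, and $\E$ refers to a uniform point $x\in\T$. The closed $t$-neighbourhood of a set $S$ is $S^{[t]}$. The reduced denominator of a rational $\xi\in\T$ is $\den(\xi)$, and $\tau$ is the divisor function. All constants implied by $\ll$ and $O(\cdot)$ are absolute. In particular they do not depend on $\D$.

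\subsection{Targets}

For $H\ge1$ put $Q_n=(H/D_n)^{1/2}$ and
\[
R_n(H)=\{\xi\in\T\text{ rational}:\ \den(D_n\xi)\le Q_n\}
=\Big\{\frac p{D_nk}:\ p\in\Z,\ 1\le k\le Q_n\Big\}.
\]
This set is invariant under translation by $1/D_n$, and it is empty if $D_n>H$. For a set $J$ of indices write
\[
P_J(H)=\bigcup_{n\in J}R_n(H),\qquad P(H)=\bigcup_{n\ge0}R_n(H).
\]
Thus $P(H)$ consists of the fractions $p/q$, reduced or not, with $H(q)\le H$. Our targets are neighbourhoods of the sets $P(H)$.

\subsection{Potential well: definition, and genealogy of the problem}

A rational point can belong to several families $R_n(H)$, so hits come in clusters as $n$ varies. Let $J\neq\emptyset$, with $D_n\le H$ for all $n\in J$. Choose uniformly a pair $(n,\xi)$ with $n\in J$ and $\xi\in R_n(H)$. We say that it \emph{escapes} if $\xi\notin R_{n'}(H)$ for all $n'>n$ in $J$. The \emph{potential well} is the probability of escape. Each point escapes exactly once, so it equals
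\[
\rho(J,H)=\frac{\#P_J(H)}{\sum_{n\in J}\#R_n(H)} .
\]
In \cite{AAG} only the first possible return has to be excluded. Here we exclude all later returns.

The results closest to ours are the following.

\begin{itemize}
\item For ordinary approximation, Kurzweil \cite{Ku} showed that the set of $x$ with $q\|qx\|\ge c$ for all $q$ has codimension of order $c$ as $c\to0$. This is the model for our theorems.

\item Einsiedler and Kleinbock \cite{EK} proved by measure rigidity that $\Mad^0_\D$ has Hausdorff dimension zero in the $p$-adic case. Their theorem does not allow a growing weight.

\item In the $p$-adic case, Bugeaud, Haynes and Velani \cite{BHV} showed that $\Mad^\lambda_\D$ is null for $\lambda\le2$ and has full measure for $\lambda>2$. Harrap and Haynes \cite{HH} extended the metric theory to more general $\D$, using the counting function of $(D_n)$.

\item Bugeaud and Moshchevitin \cite{BM} obtained full dimension for $\lambda=2$ in the $p$-adic case. They used the local lemma method of Peres and Schlag \cite{PS}.

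\item Badziahin and Velani \cite{BV} obtained full dimension for every $\D$ with the weight $\log q\,\log\log q$. For $d_n=2^{2^n}$ they reached $\log\log q\,\log\log\log q$. These are the best earlier results known to us. Their Cantor sets allow removals to be charged to several earlier generations, and our induction in Section \ref{sec:lower} follows that scheme.

\item The same iterated logarithm appears in the work of Badziahin \cite{Ba} and of Fregoli and Kleinbock \cite{FK} on products of real approximations, a problem we do not treat.
\end{itemize}

\section{Main results}\label{sec:results}

\subsection{The critical weight}

The number of nonempty families at height $H$ is
\[
m(H)=\#\{n\ge0:\ D_n\le H\}.
\]
We define $f_\D(q)=m(H(q))$ and, for $c>0$,
\[
\Mad_\D(c)=\Big\{x\in\T:\ \liminf_{q\to\infty}q\,f_\D(q)\,|q|_\D\,\|qx\|\ge c\Big\}.
\]
For every $\D$ we have $f_\D(q)\to\infty$ and $f_\D(q)\le1+2\log_2q$. If $\D$ is bounded, then $f_\D(q)$ has the order of $\log q$.

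\subsection{Full dimension at the critical weight}

\begin{theo}\label{th:lower}
There is an absolute constant $C$ such that, for every $\D$ and every $c>0$,
\[
\dim_H\Mad_\D(c)\ge1-Cc .
\]
\end{theo}

Since $\Mad_\D(c)\subset\Mad^1_\D$ for all $c>0$, we obtain [ML2] and [ML4].

\begin{coro}
For every $\D$ and every $\lambda\ge1$, $\dim_H\Mad^\lambda_\D=1$.
\end{coro}

\begin{remark}
For $d_n=2^{2^n}$ the weight $f_\D(q)$ has the order of $\log\log q$. So Theorem \ref{th:lower} also removes the triple logarithm from \cite[Theorem 2]{BV}.
\end{remark}

\subsection{Uniform loss of dimension}

The positivity of the potential well gives the matching upper bound. We write $\dim_P$ for packing dimension, which is at least $\dim_H$.

\begin{theo}\label{th:upper}
There is an absolute constant $C$ such that, for every $\D$ and every $0<c\le1$,
\[
\dim_P\Mad_\D(c)\le1-c/C .
\]
\end{theo}

If $g(q)/f_\D(q)\to0$ and $\liminf qg(q)|q|_\D\|qx\|>0$, then $x\in\Mad_\D(1)$. This gives the following.

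\begin{coro}
If $g>0$ and $g(q)/f_\D(q)\to0$, then the set of $x$ with $\liminf qg(q)|q|_\D\|qx\|>0$ has packing dimension at most $1-1/C$. In particular:
\begin{itemize}
\item[(a)] for bounded $\D$, $\dim_H\Mad^\lambda_\D=1$ if and only if $\lambda\ge1$;
\item[(b)] for every $\D$, the exceptions to the mixed Littlewood conjecture have packing dimension at most $1-1/C$.
\end{itemize}
\end{coro}

\begin{remark}
For bounded $\D$ and $\lambda<1$, Badziahin and Velani also expect $\Mad^\lambda_\D$ to have dimension zero, and even to be empty. We do not prove this. For $p$-adic absolute values, \cite{EK} gives a much better Hausdorff dimension bound than (b).
\end{remark}

\section{Proofs of the results}\label{sec:proofs}

Two external results are used, both in Lemma \ref{lem:group} only.

\begin{itemize}
\item \emph{Siegel's formula} \cite{Si}. For a random unimodular lattice in $\R^2$, the mean number of nonzero vectors in a Borel set equals its area.
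\item \emph{Uniform mixing.} Let $N\ge1$, and let $F,F'$ be smooth vectors of mean zero in $L^2(\SL_2(\R)/\Gamma_0(N))$, taken with the invariant probability. Let $\partial$ be the derivative along $\mathrm{SO}(2)$. Then, uniformly in $N$,
\begin{equation}\label{eq:gap}
|\langle F\circ g,F'\rangle|\ll\|g\|^{-1/4}(\|F\|_2+\|\partial F\|_2)(\|F'\|_2+\|\partial F'\|_2).
\end{equation}
This is the standard consequence of Selberg's bound $\lambda_1\ge3/16$ \cite{Sel} and of \cite{CHH}; see also \cite[Section 9]{Ve}.
\end{itemize}

\subsection{Preliminary results}

Put $\Psi(H)=Hm(H)$. This function increases, and $2\Psi(H)\le\Psi(2H)\le4\Psi(H)$. Let
\[
\K(c,H_0)=\{x:\ \dist(x,P(H))\ge c/\Psi(H)\text{ for all }H\ge H_0\}.
\]
We have $qf_\D(q)|q|_\D\|qx\|=\Psi(H(q))\min_p|x-p/q|$. Therefore
\begin{equation}\label{eq:incl}
\K(c,H_0)\subset\Mad_\D(c)\subset\bigcup_{H_1\in\mathbb N}\K(c/2,H_1).
\end{equation}
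For the second inclusion, note that a point of $\Mad_\D(c)$ is irrational. So finitely many denominators impose no condition once $H$ is large.

The first lemma is the counterpart of \cite[Theorem 2(b)]{AAG}, and is proved by the same second moment method.

\begin{lemma}\label{lem:well}
Let $J\ne\emptyset$, with $D_n\le H$ for $n\in J$. Then $H\ll\#R_n(H)\le H$ for $n\in J$, and $\rho(J,H)\gg1$.
\end{lemma}

\begin{proof}
The number $\#R_n(H)$ is $D_n$ times the number of points of $\T$ with denominator at most $Q_n$. This gives the first claim.

Let $n<n'$ and $r=D_{n'}/D_n\ge2^{n'-n}$. If $\den(D_n\xi)=k$, then $\den(D_{n'}\xi)=k/(k,r)$. At most $\tau(r)Q_{n'}$ integers $k$ satisfy $k/(k,r)\le Q_{n'}$. Each such $k\le Q_n$ accounts for at most $D_nQ_n$ points. Hence
\[
\#(R_n(H)\cap R_{n'}(H))\le H\tau(r)r^{-1/2}\ll H2^{-(n'-n)/4}.
\]
By Cauchy--Schwarz,
\[
\rho(J,H)\ge\frac{\sum_{n\in J}\#R_n(H)}{\sum_{n,n'\in J}\#(R_n(H)\cap R_{n'}(H))}\gg1 .\qedhere
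\]
\end{proof}

\begin{lemma}\label{lem:pairs}
Let $0<t\le1/2$.
\begin{itemize}
\item[(a)] The number $Z$ of points of $P_J(H)$ in $x+[0,t)$ satisfies $\E Z(Z-1)\le(\#J\cdot Ht)^2$.
\item[(b)] Let $r\ge1$ be an integer and $\Sigma\subset[1,Q]$ a set of integers, and suppose $t\le r/Q^2$. Then
$Z=\#\{\xi:\ \den(\xi)\in\Sigma,\ r\xi\in x+[0,t)\}$ has variance $O(r^{9/5})$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $C_k=k^{-1}\Z/\Z$. Put $h(z)=(t-\|z\|)_+$ for $z\neq0$ in $\T$, and $h(0)=0$. Two distinct points $\xi,\xi'$ both lie in $x+[0,t)$ with probability $h(\xi-\xi')$. The mean of $h$ over $C_l$ is $\bar h_l=\frac2l\sum_{j\ge1}(t-j/l)_+$. Comparison with the integral gives
\begin{equation}\label{eq:tent}
0\le t^2-\bar h_l\le\min(t^2,2t/l)\ll t^{7/4}l^{-1/4}.
\end{equation}

(a) The set $P_J(H)$ is covered by the groups $C_{D_nk}$ with $n\in J$ and $k\le Q_n$. Their orders add up to at most $\#J\cdot H$. The difference of independent uniform elements of two such groups is uniform on some $C_l$. Now use $\bar h_l\le t^2$.

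(b) All sums below are over $\xi,\xi'$ with denominators in $\Sigma$. We have
\[
\mathrm{Var}\,Z=t\,\#\{(\xi,\xi'):r\xi=r\xi'\}+\sum_{\xi,\xi'}\big(h(r\xi-r\xi')-t^2\big).
\]
Fix $z$ with denominator $b\le Q$. If $r\xi=z$ and $\den(\xi)=k$, then $k=be$ with $e=(k,r)$. For a given $e$ there are at most $e$ such $\xi$. So $z$ has at most $\tau(r)\min(r,Q/b)$ preimages, and the first term is at most
\[
t\sum_{b\le Q}b\,\tau(r)^2r^{1/2}(Q/b)^{3/2}\ll\tau(r)^2r^{3/2}.
\]

By M\"obius inversion, the indicator of $\{\den(\xi)\in\Sigma\}$ equals $\sum_{k\le Q}c_k1_{C_k}$, where $c_k=\sum_{e:\,ek\in\Sigma}\mu(e)$. Note that $|c_k|\le Q/k$. On $C_k\times C_{k'}$ the point $r(\xi-\xi')$ is uniform on a group $C_l$ with
\[
1/l\le(k,k')(k,r)(k',r)/(kk').
\]
By \eqref{eq:tent} and Cauchy--Schwarz, the second term is
\[
\ll Q^2t^{7/4}\Big(\sum_{k,k'\le Q}(k,k')^{1/2}\Big)^{1/2}\sum_{k\le Q}\Big(\frac{(k,r)}k\Big)^{1/2}
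\ll Q^{7/2}t^{7/4}\tau(r)\le r^{7/4}\tau(r).
\]
The divisor bound completes the proof.
\end{proof}

From now on $\eps\in(0,1]$ and an integer $L\ge0$ are fixed. Given $H$, we write
\[
m=m(H),\qquad\ell=\frac\eps{mH},\qquad\delta=H\ell=\frac\eps m,\qquad P^i_J=P_J(2^{-i}H)\quad(0\le i\le L).
\]
Index sets are contained in $\{0,\dots,m-1\}$. The words ``$H$ large'' mean that $m$ exceeds a number depending only on $\eps$ and $L$. In particular we assume $L+1\le m$ and $1/\delta\le m^2$. For a function $\phi$ on $\T$ put $\phi_t(x)=\phi(x+t\ell)$.

\begin{defi}
A \emph{list of size $w$} is a family of at most $w$ intervals contained in $[-w\ell,w\ell]$. The \emph{pattern} of $J$ at $x$ is the set of pairs $(i,U)$, with $U$ in the list, such that $P^i_J$ meets $x+U$. A function $\phi:\T\to[0,1]$ is \emph{$(J,w)$-local} if, for some list of size $w$, it depends only on this pattern.
\end{defi}

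The next lemma gives decorrelation for families whose orders $Q_n$ are close on a logarithmic scale. Its proof uses the thickening argument of Margulis, as in \cite{KM}.

\begin{lemma}\label{lem:group}
Let $H$ be large and $B,w\ge m$. Suppose $B\le Q_n\le B^{33/32}$ for all $n\in J$. If $\phi,\phi'$ are $(J,w)$-local and $t>0$, then
\[
|\Cov(\phi,\phi'_t)|\ll w^5t^{-1/12}+(w+t)^5B^{-1/48}.
\]
\end{lemma}

\begin{proof}
We may assume $J\ne\emptyset$. Let $n_0=\min J$, $Q=Q_{n_0}$, $e_n=D_n/D_{n_0}$ and $N=\max_{n\in J}e_n\le B^{1/16}$.

\emph{Lifting.} Let $Y$ be the space of pairs of planar lattices $\Lambda'\subset\Lambda$ with $\Lambda$ unimodular and $\Lambda/\Lambda'$ cyclic of order $N$. It is isomorphic to $\SL_2(\R)/\Gamma_0(N)$. It covers the space of unimodular lattices with degree at most $N^2$. For $n\in J$, let $\Lambda_n$ be the unique intermediate lattice of index $e_n$ in $\Lambda$, multiplied by $e_n^{-1/2}$. Under the invariant probability of $Y$, each $\Lambda_n$ is a random unimodular lattice.

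Let $y_0=(\Z^2,N\Z\times\Z)$, and put
\[
u_s(v_1,v_2)=(v_1,v_2-sv_1),\qquad a(v_1,v_2)=(v_1/Q,Qv_2),\qquad y(x)=a\,u_{D_{n_0}x}\,y_0 .
\]
Note that $u_1y_0=y_0$ and $y(x+t\ell)=u_{t\delta}y(x)$. At $y(x)$, the vectors of $\Lambda_n$ with $v_1>0$ are given by
\[
v_1=\frac k{Q_n},\qquad\frac{v_2}{v_1}=H\Big(\frac p{D_nk}-x\Big)\qquad(k\ge1,\ p\in\Z).
\]
So $R_n(2^{-i}H)$ meets $x+U$ exactly when $\Lambda_n$ meets the triangle
\[
\{0<v_1\le2^{-i/2},\ v_2/v_1\in HU\}\subset[0,1]\times[-w,w].
\]
This defines patterns on all of $Y$. It gives functions $F,F':Y\to[0,1]$ of the pattern with $\phi(x)=F(y(x))$ and $\phi'(x)=F'(y(x))$.

\emph{Smoothing.} Let $\eta$ be small and $O_\eta=\{g:\|g^{\pm1}-\mathrm{Id}\|\le\eta\}$. Let $C_0$ be a large absolute constant. If some $g\in O_{C_0\eta}$ changes the pattern of $y$, then some $\Lambda_n$ has a nonzero vector within $O(\eta w)$ of the boundary of one of the triangles. There are at most $m(L+1)w\le w^3$ triples $(n,i,U)$. By Siegel's formula, the pattern is therefore constant on $O_{C_0\eta}y$ for all $y$ outside a set $Y_\eta$ of measure $O(\eta w^5)$.

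Take a smooth probability density on $O_\eta$ which is $O(\eta^{-3})$ and has first derivatives $O(\eta^{-4})$. Let $\mathcal B$ be the corresponding averaging operator on $L^2(Y)$. By \eqref{eq:gap}, on functions of mean zero,
\begin{equation}\label{eq:smooth}
\|\mathcal B((\mathcal BF)\circ g)\|_2\ll\eta^{-2}\|g\|^{-1/4}\|F\|_2 .
\end{equation}
Also $\mathcal BF=F$ and $\mathcal BF'=F'$ outside sets of measure $O(\eta w^5)$. Taking $\eta=t^{-1/12}$, we get
\begin{equation}\label{eq:haar}
|\Cov_Y(F,F'\circ u_{t\delta})|\ll\eta w^5+\eta^{-2}(t\delta)^{-1/4}\ll w^5t^{-1/12}.
\end{equation}
For bounded $t$ the final bound is trivial.

\emph{Equidistribution.} Let $y$ be uniform on the closed orbit $\{u_sy_0\}$. Let $g_1,g_2,g_3$ be independent, with the density chosen above. The law of $g_3y$ has density $O(N^2\eta^{-3})$ on $Y$, since its projection to the space of lattices has density $O(\eta^{-3})$. Put $F^+=F+1_{Y_\eta}$. By \eqref{eq:smooth},
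\[
\E F^+(g_1ag_2g_3y)\le\int_YF+O\big(\eta w^5+N^2\eta^{-5}B^{-1/4}\big).
\]
Write $g_2g_3=g_4u_s$, with $g_4$ upper triangular and within $O(\eta)$ of the identity. Then $g_1ag_2g_3y=g\,a\,u_sy$, where $g=g_1ag_4a^{-1}\in O_{C_0\eta}$. We have $F(au_sy)\le F^+(gau_sy)$, and $u_sy$ has the same law as $y$. So the left side above is at least $\E\phi$. Take $\eta=B^{-1/48}$ and repeat the argument for $1-F$. This yields
\begin{equation}\label{eq:equi}
\Big|\E\phi-\int_YF\Big|\ll w^5B^{-1/48}.
\end{equation}
The product $\phi\phi'_t$ is $(J,2w+t)$-local and lifts to $F\cdot(F'\circ u_{t\delta})$. Apply \eqref{eq:equi} to $\phi$, $\phi'$ and $\phi\phi'_t$, and use \eqref{eq:haar}.
\end{proof}

\subsection{Averaging the targets}

\subsubsection{Short windows}

We approximate by a Poisson process through successive conditional probabilities, in the manner of Serfling \cite{Ser}.

\begin{prop}\label{prop:poisson}
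Let $H$ be large and let $I$ be an index set. There are numbers $\theta_0\ge\dots\ge\theta_L\ge\theta_{L+1}=0$ with the following property. Let $\Pi^0\supset\dots\supset\Pi^{L+1}=\emptyset$ be random subsets of $\R$ whose differences $\Pi^i\setminus\Pi^{i+1}$ are independent Poisson processes of intensities $(\theta_i-\theta_{i+1})/\ell$. For $w\le m^{1/20}$, replacing the sets $P^i_I-x$ by $\Pi^i$ changes the mean of any $(I,w)$-local function by at most $m^{-1/10}$.

Moreover, if $\#I\ge m^{4/5}$, then $\theta_i\gg2^{-i}\eps\,\#I/m$ for $0\le i\le L$.
\end{prop}

\begin{proof}
Cut $\{0,\dots,m-1\}$ into consecutive stretches of length $\lceil m^{1/2}\rceil$, the last possibly shorter. Discard the last $\lceil m^{1/4}\rceil$ indices of each full stretch. What remains of $I$ in a stretch is called a \emph{block}. There are $O(m^{3/4})$ discarded indices. Their families meet the window $x+[-w\ell,w\ell]$ with probability $O(m^{3/4}Hw\ell)=O(m^{-1/5})$.

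Define $\theta_i=\ell\sum_\beta\#P^i_\beta$, summing over the blocks. All but at most $L$ indices satisfy $D_n\le2^{-i}H$. Lemma \ref{lem:well}, applied in each block at height $2^{-i}H$, gives the lower bound for $\theta_i$.

The endpoints of the list cut $[-w\ell,w\ell]$ into at most $2w+1$ intervals $U$. Let $Z_\beta$ be the vector of the numbers of points of $P^i_\beta\setminus P^{i+1}_\beta$ in the sets $x+U$, where $P^{L+1}_\beta=\emptyset$. Let $Z'_\beta$ have independent Poisson coordinates with the same means. It suffices to compare $(Z_\beta)$ with independent vectors $(Z'_\beta)$.

Write $|Z|$ for the sum of the coordinates of $Z$. Any random vectors $Z,Z'$ with nonnegative integer coordinates satisfy
\begin{equation}\label{eq:tv}
d_{TV}(Z,Z')\le\sum_j|\E Z_j-\E Z'_j|+\E|Z|(|Z|-1)+\E|Z'|(|Z'|-1).
\end{equation}
Indeed, let $A$ be a set not containing $0$, and let $\mathbf e_j$ be the unit vectors. Then $1_A(Z)-\sum_{j:\,\mathbf e_j\in A}Z_j$ vanishes if $|Z|\le1$, and has modulus at most $|Z|$ otherwise.

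Fix a block $\beta$, and let $s$ be the first index of the next stretch. The vectors of all later blocks are functions of $D_sx\in\T$. We apply \eqref{eq:tv} conditionally on $D_sx$ and then take the mean. For the last stretch no conditioning is needed. By Lemma \ref{lem:pairs}(a), the last two terms contribute $O(w^2/m)$.

For the first term, assign each point of $P^i_\beta$ to the index $n\in\beta$ at which it escapes. Whether $\xi$ escapes at $n$ depends only on $\den(D_n\xi)$, since this number determines $\den(D_{n'}\xi)$ for $n'>n$. Hence
\[
P^i_\beta=\bigsqcup_{n\in\beta}\{\xi:\ \den(D_n\xi)\in\Sigma_{n,i}\},\qquad\Sigma_{n,i}\subset[1,Q_n].
\]
Put $r=D_s/D_n\ge2^{m^{1/4}}$. Given $D_sx$, the point $D_nx$ is uniform among its $r$ possible values. So the conditional mean number of points of the $n$-th piece in $x+U$ is
\[
r^{-1}\#\{\xi:\ \den(\xi)\in\Sigma_{n,i},\ r\xi\in D_sx+D_sU\}.
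\]
We have $D_s|U|\le2w\delta D_s/H\le\min(1/2,r/Q_n^2)$. By Lemma \ref{lem:pairs}(b), this conditional mean is within $O(r^{-1/10})$ of its expectation in $L^1$.

Now couple the blocks one at a time, from the last to the first. The total error, including the discarded families, is
\[
\ll m^{-1/5}+w^2m^{-1/2}+m(L+1)w\,2^{-m^{1/4}/10}.
\]
For $H$ large the error is at most $m^{-1/10}$.
\end{proof}

\subsubsection{Long windows}

Put $A_W\phi=W^{-1}\int_0^W\phi_t\,dt$. If $W'$ is an integer multiple of $W$, then $A_{W'}\chi$ is an average of translates of $A_W\chi$, so its norms are no larger. Also
\begin{equation}\label{eq:var}
\|A_W\chi\|_2^2\le\frac2W\int_0^W|\E\chi\chi_t|\,dt .
\end{equation}

\begin{prop}\label{prop:average}
There are absolute integers $\kappa,\Gamma\ge3$ with the following property. For $H$ large, $\{0,\dots,m-1\}$ splits into $\kappa$ \emph{classes} such that
\[
\|A_{w^\Gamma}\phi-\E\phi\|_1\le1/w
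\]
for every class $I$, every integer $w\ge2$ and every $(I,w)$-local $\phi$.
\end{prop}

\begin{proof}
Put $B_s=m^{(33/32)^s}$. Define the \emph{groups}
\[
G_0=\{n<m:\ Q_n<B_1\},\qquad G_s=\{n<m:\ B_s\le Q_n<B_{s+1}\}\quad(s\ge1).
\]
Choose $\kappa$ so that $\gamma:=(33/32)^{\kappa-1}\ge10^5$. A class is the union of the $G_s$ with $s$ in one residue class modulo $\kappa$.

First let $w\le m^{1/200}$, and take $W=w^6$. For $t\le W$ the product $\phi\phi_t$ is $(I,w^7)$-local. For $t>2w$ its factors are independent in the Poisson model. So Proposition \ref{prop:poisson} gives $|\Cov(\phi,\phi_t)|\le3m^{-1/10}\le3w^{-20}$ for $2w<t\le W$. By \eqref{eq:var},
\[
\|A_W\phi-\E\phi\|_2^2\le4w^{-5}+6w^{-20}\le w^{-2}.
\]

In the remaining case we may replace $w$ by $w^{200}$, and so assume $w\ge m$. Put $W=w^{120}$ and $v=3W$. Call a nonempty group $G_s\subset I$ \emph{long} if $B_s\ge v^\gamma$, and \emph{short} otherwise. A long group has $s\ge\kappa$.

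\emph{Step 1: the long groups are almost independent.} Fix a list of size $v$, and a function with values in $[0,1]$ of the patterns of the individual groups of $I$. We claim that its mean changes by $O(m/v)$ if each long group $G_s$ is read at its own independent uniform point $x_s$.

We replace the groups one at a time, in decreasing order of $s$, and freeze the variables already introduced. Consider the turn of $G_s$, and put $b=B_s^{1/\gamma}=B_{s-\kappa+1}\ge v$. If $I$ has no lower group there is nothing to prove. Otherwise let $n_0$ be the smallest index in its lower groups. Then $Q_{n_0}<b$. The lower patterns have period $1/D_{n_0}=\pi\ell$, where
\[
1\le\pi=Q_{n_0}^2/\delta\le b^4 .
\]
One period contains at most $mb^2$ points of the lower families. A pattern changes only when an endpoint of the list crosses such a point. So, outside a null set, the lower patterns jointly take $O(b^4)$ values $\omega$.

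Given $\omega$, our function is a $(G_s,v)$-local function $\phi^\omega$. Let $1_\omega$ be the indicator that the value is $\omega$. We use its periodicity to average along a progression, as in \cite[Section 3]{Ve}. With $M=\lceil b^{180}\rceil$, Lemma \ref{lem:group} gives
\begin{align*}
|\E(\phi^\omega-\E\phi^\omega)1_\omega|^2
&\le\mathrm{Var}\Big(\frac1M\sum_{0\le j<M}\phi^\omega_{j\pi}\Big)\\
&\ll b^5M^{-1/12}+(Mb^4)^5b^{-\gamma/48}\ll b^{-10}.
\end{align*}
Summing over $\omega$, this replacement costs $O(1/b)=O(1/v)$. There are at most $m$ groups, so the claim follows. By scaling, it also holds for functions with values in $[-1,1]$.

\emph{Step 2: averaging out the long groups.} Let $\psi(x)$ be the mean of $\phi$ when the short groups are read at $x$ and the long ones at independent points. Put $\chi=\phi-\psi$. For $0<t\le W$, Step 1 applies to $\chi\chi_t$. In the independent model, $\E\chi\chi_t$ is the mean of $\Cov(\phi,\phi_t\mid x)$.

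Reveal the variables $x_s$ one at a time. This writes the covariance as a sum over the long groups of averaged covariances in the single variable $x_s$. Each of them is between a $(G_s,w)$-local function and the shift by $t$ of another. As $B_s\ge v^\gamma$, Lemma \ref{lem:group} gives
\[
|\E\chi\chi_t|\ll mw^5t^{-1/12}+m/v .
\]
By \eqref{eq:var}, $\|A_W\chi\|_2\ll w^{-2}$. In particular $|\E\phi-\E\psi|\ll w^{-2}$.

\emph{Step 3: averaging out the short groups.} Their indices satisfy $Q_n<v^{2\gamma}$. So $\psi$ has a period at most $v^{4\gamma+2}\ell$. Take $W'=w^{\Gamma_0}\ge w^2v^{4\gamma+2}$, with $\Gamma_0$ an absolute integer. Then $|A_{W'}\psi-\E\psi|\le w^{-2}$. Together with Step 2 this gives $\|A_{W'}\phi-\E\phi\|_1\ll w^{-2}$. Since $w\ge m$ is large, the norm is at most $1/w$. The proposition holds with $\Gamma=200\Gamma_0$.
\end{proof}

\subsubsection{The conditional probability of a hit}

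The next proposition plays a role similar to the mixing hypothesis of \cite{AAG}. It assumes no independence between the surviving set $S$ and the target. It asks only that the neighbourhoods of $S$ grow slowly. Put $\Gamma_1=9\Gamma^2$.

\begin{prop}\label{prop:transfer}
Let $H$ be large, $I$ a class, $w\ge2$ an integer and $\phi$ an $(I,w)$-local function. Let $0\le a\le1/(2\Gamma_1)$. Suppose that a Borel set $S$ satisfies $|S^{[R\ell]}|\le VR^a$ for all $R\ge1$. Then
\[
\int_S\phi\ll V\,w^{a\Gamma_1}\big(\E\phi+1/w\big).
\]
\end{prop}

\begin{proof}
Put $w_r=w^{(3\Gamma)^r}$ and $\phi^0=\phi$. Given an $(I,w_r)$-local function $\phi^r$, let $W=w_r^\Gamma$ and define
\[
\tilde\phi^r=W^{-2}\sum_{0\le j<W^2}\phi^r_{j/W},\qquad\phi^{r+1}=(\tilde\phi^r-\E\phi^r)_+ .
\]
Then $\phi^{r+1}$ is $(I,w_{r+1})$-local.

A shift by at most $\ell/W$ changes $\phi^r$ only if one of at most $2w_r$ endpoints crosses one of at most $mH$ points. Hence $\|\tilde\phi^r-A_W\phi^r\|_1\le2w_r/W\le1/w_r$. By Proposition \ref{prop:average},
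\[
\E\phi^{r+1}\le2/w_r .
\]
For any Borel set $S'$, translation invariance gives
\[
\int_{S'}\phi^r\le\int_{S'^{[W\ell]}}\tilde\phi^r\le|S'^{[W\ell]}|\,\E\phi^r+\int_{S'^{[W\ell]}}\phi^{r+1}.
\]
We iterate this inequality. Since $w_0^\Gamma+\dots+w_r^\Gamma\le w_{r+1}$ and $\E\phi^r\to0$,
\[
\int_S\phi\le|S^{[w_1\ell]}|\,\E\phi+\sum_{r\ge0}\frac2{w_r}|S^{[w_{r+2}\ell]}|
\le Vw^{a\Gamma_1}\E\phi+2V\sum_{r\ge0}w_r^{a\Gamma_1-1}.
\]
As $a\Gamma_1\le1/2$, the last series is at most a constant times its first term.
\end{proof}

\subsection{Proof of Theorem \ref{th:lower}}\label{sec:lower}

We may assume that $c$ is smaller than an absolute constant. Take $\eps=16c$, $L=0$ and $w=\lceil1/\eps\rceil$. Put $a=8C_1\eps$, where $C_1$ is the absolute constant in \eqref{eq:hit} below. For small $c$ we have $a\le1/(2\Gamma_1)$ and $w^{a\Gamma_1}\le2$.

Choose $k_0$ so that $H=2^k$ is large for all $k\ge k_0$. Let $\ell_k=\eps/\Psi(2^k)$, and let $s_k$ be the power of $1/2$ in $(\ell_k/8,\ell_k/4]$. Then $s_k/s_{k+1}\in\{2,4\}$ and $s_k\le2^{-k}$. A \emph{$k$-cell} is a closed dyadic interval of length $s_k$.

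Suppose that $\K=\K(c,2^{k_0+1})$ has zero $(1-a)$-dimensional Hausdorff measure. Cover it by open intervals $U_j$ with
\[
0<|U_j|<s_{k_0},\qquad\sum_j|U_j|^{1-a}\le a/24 .
\]
Say that $U_j$ has level $k$ if $s_k\le|U_j|<s_{k-1}$. We shall find a point of $\K$ outside every $U_j$.

Put $S_k=\T$ for all integers $k\le k_0$. For $k>k_0$, let $S_k$ be the union of the $k$-cells in $S_{k-1}$ which are at distance at least $\ell_k/4$ from $P(2^k)$ and meet no $U_j$ of level $k$. We prove by induction that
\begin{equation}\label{eq:hazard}
|S_k|\ge2^{-a}|S_{k-1}| .
\end{equation}

Let $k>k_0$ and assume \eqref{eq:hazard} for all smaller indices. Given $R\ge1$, put $u=\lceil\log_2(8R)\rceil$. Either $S_{k-u}=\T$, or $S_{k-u}$ consists of cells of length at least $R\ell_k$. In both cases
\[
|S_{k-1}^{[R\ell_k]}|\le3|S_{k-u}|\le3\cdot2^{au}|S_{k-1}|\le48R^a|S_{k-1}| .
\]
For each class $I$ at height $2^k$, let $\phi_I(x)$ indicate that $P_I(2^k)$ meets $x+[-\ell_k/2,\ell_k/2]$. This function is $(I,w)$-local, and its mean is at most $\eps$. On a cell removed for being too close to $P(2^k)$ we have $\sum_I\phi_I\ge1$. By Proposition \ref{prop:transfer}, these cells have total measure at most
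\begin{equation}\label{eq:hit}
C_1\eps\,w^{a\Gamma_1}|S_{k-1}|\le\tfrac a4|S_{k-1}| .
\end{equation}

An interval $U_j$ of level $k$ meets at most six $k$-cells, and $s_k\le2^{-ak}|U_j|^{1-a}$. So the cells removed because of the cover have total measure at most $\frac a42^{-ak}\le\frac a4|S_{k-1}|$. Since $1-a/2\ge2^{-a}$, this proves \eqref{eq:hazard}.

The sets $S_k$ are compact, nested and nonempty. Let $x$ lie in all of them. Then $x$ lies in no $U_j$. If $H\ge2^{k_0+1}$ and $2^{k-1}<H\le2^k$, then
\[
\dist(x,P(H))\ge\frac{\eps}{4\Psi(2^k)}\ge\frac c{\Psi(H)} .
\]
Thus $x\in\K$, which is a contradiction. Hence $\dim_H\K\ge1-128C_1c$, and \eqref{eq:incl} gives the theorem. \qed

\subsection{Proof of Theorem \ref{th:upper}}

By \eqref{eq:incl}, it is enough to bound the upper box dimension of $\K=\K(c/2,H_1)$ for each $H_1$. Take $\eps=c/8$ and $L=\lceil C_2/\eps\rceil$, where $C_2$ is a large absolute constant. Put
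\[
w=2^{L+1},\qquad a=\frac1{2\Gamma_1(L+1)}\gg c .
\]
Then $w^{a\Gamma_1}\le2$. Let $H\ge2^LH_1$ be large, and choose a class $I$ with $\#I\ge m/\kappa$. Let $\phi(x)$ indicate that
\[
P^i_I\cap\big(x+[2^i\ell,2^{i+1}\ell)\big)=\emptyset\qquad\text{for all }0\le i\le L .
\]
This function is $(I,w)$-local. The distance from $\K$ to $P(2^{-i}H)$ is at least $4\eps/\Psi(2^{-i}H)\ge2^{i+2}\ell$. Therefore $\phi=1$ on $\K^{[\ell]}$.

The intervals above are disjoint. So Proposition \ref{prop:poisson} gives the exponential bound
\[
\E\phi\le\exp\Big(-\sum_{i=0}^L2^i\theta_i\Big)+m^{-1/10}\le e^{-c_0\eps L}+m^{-1/10},
\]
where $c_0>0$ is absolute. This is where the positivity of the potential well enters. By taking $C_2$ large, and then $H$ large, we can make $\E\phi+1/w$ smaller than any given absolute constant.

Define the nonincreasing function $V(t)=\sup_{u\ge t}u^{-a}|\K^{[u]}|$. For $S=\K^{[\ell]}$ and $R\ge1$,
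\[
|S^{[R\ell]}|\le|\K^{[2R\ell]}|\le V(2\ell)(2\ell)^aR^a .
\]
With a suitable $C_2$, Proposition \ref{prop:transfer} now yields
\[
|\K^{[\ell]}|=\int_S\phi\le\tfrac18V(2\ell)(2\ell)^a .
\]
For every sufficiently small $t$, say $t\le t_0$, some admissible $H=2^k$ has $t\le\ell\le4t$. Hence
\[
t^{-a}|\K^{[t]}|\le\tfrac18\,8^aV(2t)\le V(2t)\qquad(t\le t_0).
\]
By induction on $j$, $V(2^{-j}t_0)=V(t_0)$ for all $j\ge0$. Thus $|\K^{[t]}|\le V(t_0)t^a$ for all $t>0$, and the upper box dimension of $\K$ is at most $1-a$. \qed

\end{document}
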